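\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sv}{\mathfrak s}

\title[A conditional Oseledets theorem]{A conditional Oseledets theorem with applications to the exact mixing rate of random incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The semi-invertible Oseledets theorem of Froyland, Lloyd and Quas was intended as a step towards a rigorous theory of coherent structures in aperiodic fluid flow. It requires quasi-compactness, which fails for the Perron--Frobenius cocycle of an incompressible flow on the Sobolev spaces $H^{-s}$ used to measure mixing. We show that a splitting survives if quasi-compactness holds only one vector at a time, in conditional expectation given the past. We apply this to stationary ergodic volume-preserving diffeomorphisms with non-degenerate noise, in any dimension, without diffusion and without any hyperbolicity assumption. For $0<s\le1/2$ we obtain an Oseledets splitting and compute the essential exponent exactly: it is half the almost sure exponential rate of $\int\|(Df^{(n)}_\omega)^{-1}\|^{-2s}\,dm$. The almost sure mixing rate in $H^{-s}$ is therefore either this stretching exponent or the exponent of a finite-dimensional space of coherent structures, whichever gives the slower decay. Both cases occur.
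\end{abstract}

\maketitle

\section{Introduction}

A randomly stirred incompressible fluid is modelled by an ergodic system $\sigma\colon\Omega\to\Omega$ together with a volume-preserving diffeomorphism $f_\omega$ for each $\omega\in\Omega$. After $n$ steps a passive scalar $\varphi$ has become $\LL^{(n)}_\omega\varphi=\varphi\circ(f^{(n)}_\omega)^{-1}$, where $f^{(n)}_\omega=f_{\sigma^{n-1}\omega}\circ\cdots\circ f_\omega$. Mixing is measured by the decay of this function in a Sobolev space $H^{-s}$. The case $s=1/2$ is the mix-norm of Mathew, Mezi\'c and Petzold \cite{MMP}.

Physicists have given two accounts of what sets the exponential rate, mostly for the related problem of variance decay at small diffusivity.

\begin{description}
\item[Local control] The rate comes from averaging a negative power of the stretching over fluid trajectories, so that weakly stretched regions dominate \cite{AFOG,BF}.
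\item[Global control] The rate is that of a large-scale pattern, a `strange eigenmode' \cite{Pierrehumbert} or `coherent structure' \cite{FLQ1,FLS}, which travels with the flow and outlives the local prediction.
\end{description}

Asymptotic and numerical studies indicate that either mechanism can prevail \cite{HV,TAO}. Froyland, Lloyd and Quas \cite{FLQ1,FLQ2} proposed that coherent structures are Oseledets subspaces of the cocycle $\LL$. They proved that such subspaces exist for random expanding interval maps, and left fluid flows as a goal.

We construct these subspaces for non-degenerate random incompressible flows. We then prove that, for almost every realization and every $0<s\le1/2$, the two mechanisms above are the only ones: the rate is exactly the slower of the two.

\subsection{Set-up}\label{sec:setup}

Let $\sigma$ be an invertible ergodic measure-preserving transformation of a Lebesgue space $(\Omega,\FF,\PP)$, and write $S_nh=\sum_{j=0}^{n-1}h\circ\sigma^j$. A \emph{cocycle} on a separable real Banach space $X$ is a strongly measurable family of bounded operators $\LL_\omega$ with $\int\log^+\|\LL_\omega\|\,d\PP<\infty$. Put $\LL^{(n)}_\omega=\LL_{\sigma^{n-1}\omega}\cdots\LL_\omega$ and
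\[
\lambda(\omega,v)=\limsup_{n\to\infty}\frac1n\log\|\LL^{(n)}_\omega v\|,
\qquad \VV_\alpha(\omega)=\{v\in X:\lambda(\omega,v)\le\alpha\}.
\]
We say that $v$ has \emph{rate} $\lambda$ if the upper limit is a limit, equal to $\lambda$. Let $\|A\|_{\rm ic}$ be the infimum of the radii $\rho$ such that finitely many $\rho$-balls cover the image of the unit ball under $A$. The almost sure limits of $\frac1n\log\|\LL^{(n)}_\omega\|$ and $\frac1n\log\|\LL^{(n)}_\omega\|_{\rm ic}$ are denoted by $\lambda^*$ and $\kappa^*$. The cocycle is \emph{quasi-compact} if $\kappa^*<\lambda^*$.

\begin{definition}
A \emph{bundle} is a family of finite-dimensional subspaces $U(\omega)\subset X$, spanned by countably many measurable maps $\Omega\to X$, such that $\LL_\omega U(\omega)=U(\sigma\omega)$ almost surely.
\end{definition}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, with normalized volume $m$. The norm of $H^s$ is $\|(1-\Delta)^{s/2}\varphi\|_{L^2}$. We fix $r>d/2$. Let $\hat m$ be the normalized Liouville measure on the unit cotangent bundle $S^*M$. A diffeomorphism $f$ acts on covectors by $Df^{-\top}$, and so induces a map $\hat f$ of $S^*M$.

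\begin{definition}\label{def:flow}
A \emph{random incompressible flow} is an ergodic shift-invariant probability $\PP$ on the space $\Omega$ of sequences $(\omega_j)_{j\in\mathbb Z}$ of $C^\infty$ volume-preserving diffeomorphisms of $M$, such that $\log^+\|\omega_0\|_{C^2}$ is integrable. We put $f_\omega=\omega_0$ and $\LL_\omega\varphi=\varphi\circ f_\omega^{-1}$.

The flow is \emph{non-degenerate} if there are $\ell\ge1$ and $D<\infty$ such that, for every $z\in S^*M$, the conditional law of $\hat f^{(\ell)}_\omega z$ given $\HH$ is at most $D\hat m$. Here $\HH$ is the sigma-algebra generated by the $\omega_j$ with $j\notin[0,\ell)$.
\end{definition}

Non-degeneracy concerns the motion of a single covector and requires no independence. It holds for Pierrehumbert's random sine flow, for hypoelliptic Kraichnan flows, and for any random incompressible flow after an arbitrarily small independent perturbation (Section \ref{sec:examples}).

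\subsection{Multiplicative ergodic theorems and mixing}

The theorem of Oseledets \cite{Oseledec} was extended to quasi-compact cocycles by Thieullen \cite{Thieullen}. Froyland, Lloyd and Quas showed that the operators need not be injective for a splitting to exist, first for matrices \cite{FLQ1} and then for $\PP$-continuous cocycles on Banach spaces \cite{FLQ2}. We use the strongly measurable version.

\begin{theorem}[Gonz\'alez-Tokman and Quas \cite{GTQ}]\label{thm:GTQ}
For every cocycle and every $\alpha>\kappa^*$ there are finitely many bundles $E_i$, possibly none, and distinct numbers $\lambda_i>\alpha$ such that almost surely $X=\bigoplus_iE_i(\omega)\oplus\VV_\alpha(\omega)$ and every non-zero vector of $E_i(\omega)$ has rate $\lambda_i$. The associated projections are bounded. If $\dim X<\infty$, one may take $\alpha=-\infty$.
\end{theorem}

This says nothing about a flow acting on $H^{-s}$, $0<s\le1$. Interpolation and testing on wave packets show that both $\|\LL^{(n)}_\omega\|$ and $\|\LL^{(n)}_\omega\|_{\rm ic}$ equal $\sup_x\|Df^{(n)}_\omega(x)\|^s$, so $\kappa^*=\lambda^*\ge0$. Anisotropic spaces restore quasi-compactness for maps close to a fixed Anosov diffeomorphism \cite{DFGV}, but the usual models of random stirring are not uniformly hyperbolic.

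For those models, almost sure exponential mixing at some unspecified rate has been proved using the two-point motion \cite{DKK,BBPS,BCG}. Coti Zelati, Drivas and Gvalani \cite{CDG} found an exact mean-square rate for a self-similar Gaussian field on $\mathbb R^d$. Blumenthal and Zhang \cite{BZ} showed that a large Lyapunov exponent is compatible with slow mixing. The work closest to ours is that of Bedrossian, Flynn and Punshon-Smith \cite{BFPS} and of DeWitt and Dolgopyat \cite{DD}; see also \cite{ACF}. These authors showed that high frequencies contract on average in $H^{-s}$ for small $s$. They deduced, respectively, decay of the expected norm and an essential spectral gap for the averaged operator. To our knowledge, neither an Oseledets splitting nor an exact almost sure mixing rate has been obtained for such flows.

Our first result, Theorem \ref{thm:MET}, replaces $\kappa^*$ in Theorem \ref{thm:GTQ} by a \emph{conditional index of compactness} $\kappa_c$. In the definition of $\kappa^*$ the worst vector is chosen with knowledge of the future operators. In that of $\kappa_c$ it may depend only on the past. Combined with matching upper and lower estimates for flows, this gives the following theorem. We write $\sv_k$ for the $k$th largest singular value.

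\begin{maintheorem*}
Consider a non-degenerate random incompressible flow. For $0\le t\le1$ the limit
\begin{equation}\label{eq:Lambda}
\Lambda(t)=\lim_{n\to\infty}\frac1n\log\int_M\big\|(Df^{(n)}_\omega(x))^{-1}\big\|^{-t}\,dm(x)
\end{equation}
exists and is constant almost surely. There is a finite (possibly empty) or infinite sequence $0\ge\lambda_1>\lambda_2>\cdots>\frac12\Lambda(1)$, which can accumulate only at $\frac12\Lambda(1)$, and there are non-zero bundles $E_i\subset H^{-1/2}$, such that the following hold for every $0<s\le1/2$.
\begin{enumerate}
\item Let $\alpha>\frac12\Lambda(2s)$. Almost surely, for each $\lambda_i>\alpha$, the space $E_i(\omega)$ lies in $H^{-s}$ and its non-zero vectors have rate $\lambda_i$ there. There are bounded surjections $\pi_{i,\omega}\colon H^r\to E_i(\omega)$ with
\[
\limsup_{n\to\infty}\frac1n\log\Big\|\LL^{(n)}_\omega-\sum_{\lambda_i>\alpha}\LL^{(n)}_\omega\pi_{i,\omega}\Big\|_{H^r\to H^{-s}}\le\alpha .
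\]
\item Let $\mu_1\ge\mu_2\ge\cdots$ list each $\lambda_i$ with multiplicity $\dim E_i$, continued by $-\infty$ if the list is finite. Almost surely, for every $k\ge1$,
\[
\lim_{n\to\infty}\frac1n\log\sv_k\big(\LL^{(n)}_\omega\colon H^r\to H^{-s}\big)=\max\{\mu_k,\tfrac12\Lambda(2s)\}.
\]
\item Let $\varphi\in L^2$ be non-zero almost everywhere. There is a random variable $\lambda_\varphi$ with values in $\{\lambda_i\}\cup\{-\infty\}$, not depending on $s$, such that
\[
\frac1n\log\|\LL^{(n)}_\omega\varphi\|_{H^{-s}}\longrightarrow\max\{\lambda_\varphi(\omega),\tfrac12\Lambda(2s)\}
\]
in probability. The upper limit has the same value almost surely.
\end{enumerate}
\end{maintheorem*}

Part (2) shows that the threshold in part (1) is sharp: no approximation of bounded rank has an error with exponent below $\frac12\Lambda(2s)$. The first singular value is $1$ and belongs to the constants, so $\sv_2$ is the norm on functions of mean zero. Thus \emph{the optimal almost sure mixing exponent from $H^r$ to $H^{-s}$ is $\max\{\mu_2,\frac12\Lambda(2s)\}$.} Note that no expectation is taken in \eqref{eq:Lambda}.

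\begin{remark}
For $s>1/2$ our results are partial. The norm of $H^{-s}$ is decreasing and log-convex in $s$. It follows that where $\lambda_\varphi>-\infty$, the rate of $\varphi$ is $\lambda_\varphi$ for all $s\ge1/2$. Where $\lambda_\varphi=-\infty$, we obtain only that $\lambda(\omega,\varphi)$ lies between $s\Lambda(1)$ and $\frac12\Lambda(1)$. We do not treat positive diffusivity.
\end{remark}

\subsection{Overview}

Section \ref{sec:bundles} collects some facts about bundles. In Section \ref{sec:splitting} we define $\kappa_c$ and prove existence and uniqueness of the splitting. Section \ref{sec:apps} has two applications. The first is to flows that are coexpanding on average, with no assumption of non-degeneracy. The second is the Main Theorem. We finish with examples, including flows with arbitrarily many exponents $\lambda_i$.

\section{Finite-dimensional bundles}\label{sec:bundles}

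We use two consequences of Poincar\'e recurrence. A finite measurable function is bounded along a subsequence of almost every orbit. If it tends to zero along almost every orbit, then it vanishes almost everywhere.

\begin{lemma}\label{lem:bundle}
Let $U$ and $U'$ be bundles.
\begin{enumerate}
\item[(a)] The dimension of $U$ is constant and $\LL_\omega$ is injective on $U(\omega)$. There is a finite decomposition $U=\bigoplus_\lambda U^\lambda$ into bundles, with $\lambda\in[-\infty,\infty)$, such that non-zero vectors of $U^\lambda$ have rate $\lambda$. The supremum and infimum of $\frac1n\log\|\LL^{(n)}_\omega u\|$ over unit vectors $u\in U(\omega)$ converge to the largest and smallest $\lambda$ that occur.
\item[(b)] If $U\subset U'$, then $U^\lambda\subset U'^\lambda$ for each $\lambda$.
\item[(c)] $U+U'$ and $U\cap U'$ are bundles.
\item[(d)] If $X$ embeds continuously in $X'$ and $\LL$ extends to a cocycle on $X'$, then $U$ has the same decomposition in $X'$ as in $X$.
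\end{enumerate}
\end{lemma}

\begin{proof}
The dimension cannot increase along orbits, so it is constant. By John's theorem there are measurable bases of $U(\omega)$ in which the norm is uniformly equivalent to the Euclidean norm. Part (a) now follows from Theorem \ref{thm:GTQ} for matrices, together with the convergence of singular values in Oseledets' theorem.

For (b), let $p_\mu(\omega)$ be the projection of $U'(\omega)$ onto $U'^\mu(\omega)$ along the other summands. It commutes with the cocycle. The rate of a vector is the largest rate of its components, so $p_\mu$ vanishes on $U^\lambda$ if $\mu>\lambda$. If $\mu<\lambda$, the uniformity in (a) shows that $\|p_\mu|_{U^\lambda}\|$ tends to zero along orbits, so again it vanishes. This recurrence argument comes from \cite{FLQ2}.

In (c) the sum is clearly a bundle, and the intersection is one because $\LL_\omega$ is injective on the sum. For (d), each vector of $U^\lambda(\omega)$ has a rate in $X'$ by (a). Along a subsequence of the orbit the two norms on $U$ are uniformly equivalent, so that rate is $\lambda$. Now apply (b) in $X'$.
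\end{proof}

We write $U^{>\alpha}=\bigoplus_{\lambda>\alpha}U^\lambda$. By (b) and (c), any two bundles satisfy
\begin{equation}\label{eq:trivial}
\big(U^{>\alpha}+U'^{>\alpha}\big)\cap\VV_\alpha\subset(U+U')^{>\alpha}\cap\VV_\alpha=\{0\}.
\end{equation}

\section{Oseledets splitting}\label{sec:splitting}

A \emph{past} for a cocycle is a sigma-algebra $\FF_0\subset\FF$ such that $\FF_n=\sigma^{-n}\FF_0$ increases with $n$ and $\LL$ is strongly $\FF_1$-measurable.

\begin{definition}\label{def:index}
A real number $\gamma$ is \emph{admissible} if for every $\epsilon>0$ there are $T\ge1$, $\delta>0$, a bounded finite-rank operator $R$ on $X$ and a set $G\in\FF_0$ with $\PP(G)>1-\epsilon$, such that for every $v\in X$ with $\|v\|\le1$,
\begin{equation}\label{eq:adm}
\EE\Big[\log\big(\delta+\|(I-R)\LL^{(T)}_\omega v\|\big)\,\Big|\,\FF_0\Big]\le\gamma T\quad\text{almost surely on }G.
\end{equation}
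The \emph{conditional index of compactness} $\kappa_c$ is the infimum of the admissible numbers.
\end{definition}

On a Hilbert space, taking for $R$ orthogonal projections of large rank shows that $\kappa_c\le\kappa^*$. For flows we shall see that often $\kappa_c<0\le\kappa^*$.

Call a bundle $U$ \emph{$\alpha$-complete} if every $v\in X$ belongs to $U(\omega)+\VV_\alpha(\omega)$ for almost every $\omega$.

\begin{theorem}\label{thm:MET}
Let $\LL$ be a cocycle with a past. There are a unique sequence $\lambda_1>\lambda_2>\cdots>\kappa_c$, possibly finite or empty, and almost surely unique non-zero bundles $E_i$ with the following properties.
\begin{enumerate}
\item Non-zero vectors of $E_i(\omega)$ have rate $\lambda_i$.
\item For each $\alpha>\kappa_c$ only finitely many $\lambda_i$ exceed $\alpha$, and $U_\alpha=\bigoplus_{\lambda_i>\alpha}E_i$ is the smallest $\alpha$-complete bundle.
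\end{enumerate}
In particular each $v\in X$ lies almost surely in $U_\alpha(\omega)\oplus\VV_\alpha(\omega)$. Its component $\pi_\omega v\in U_\alpha(\omega)$ is continuous in probability as a function of $v$.
\end{theorem}

The null set must be allowed to depend on $v$, and $\VV_\alpha(\omega)$ need not be closed. Section \ref{sec:smooth} gives a single null set for all smooth vectors.

\subsection{Existence of an Oseledets splitting}\label{sec:existence}

We let a vector evolve, and every so often remove its $R$-part. What remains decays. The removed pieces lie in a fixed finite-dimensional space, and each is evolved by the same rule from the moment of its removal. The list of all the pieces then evolves by a cocycle to which Theorem \ref{thm:GTQ} applies. This combines a decomposition of the kind used in operator renewal theory \cite{Sarig} with the passage to a sequence space used in \cite{Thieullen,FLQ2}.

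Fix $\alpha>\kappa_c$. Choose an admissible $\gamma$ and an $\eta>0$ with $\gamma+4\eta<\alpha$. Choose $b_0>\gamma$ with $\int(\log\|\LL_\omega\|-b_0)^+\,d\PP<\eta$. Take $T,\delta,R,G$ from Definition \ref{def:index} with $\epsilon=\eta/(b_0-\gamma)$. We rescale the cocycle by setting
\[
b(\omega)=\gamma+\eta+(\log\|\LL_\omega\|-b_0)^++(b_0-\gamma)\mathbf 1_{G^c}(\omega),
\qquad\bar\LL_\omega=e^{-b(\omega)}\LL_\omega .
\]
Then $\int b\,d\PP<\alpha-\eta$. The operators $\bar\LL_\omega$ are $\FF_1$-measurable and uniformly bounded, and $\|\bar\LL_\omega\|\le e^{-\eta}$ off $G$. Define
\[
(\tau(\omega),Q_\omega)=
\begin{cases}
(T,\ (I-R)\bar\LL^{(T)}_\omega)&\text{if }\omega\in G,\\
(1,\ \bar\LL_\omega)&\text{if }\omega\notin G.
\end{cases}
\]

For $\|v\|\le1$, the variable $\xi=\log\big(\delta e^{-(\gamma+\eta)T}+\|Q_\omega v\|\big)$ is bounded above and below, uniformly in $v$. Since $b\ge\gamma+\eta$, \eqref{eq:adm} gives $\EE[\xi|\FF_0]\le-\eta T$ on $G$. Using $e^{q\xi}\le1+q\xi+Cq^2$, we find $q\in(0,1]$ and $\theta<1$ such that, both on and off $G$,
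\begin{equation}\label{eq:contract}
\EE\big[\|Q_\omega v\|^q\,\big|\,\FF_0\big]\le\theta\|v\|^q .
\end{equation}
By approximation with countably-valued vectors, \eqref{eq:contract} also holds for bounded $\FF_0$-measurable $v$.

Let $t_0=0$ and $t_{j+1}=t_j+\tau(\sigma^{t_j}\omega)$. Put $c_n(\omega)=1$ if $n=t_{j+1}$ for some $j$ with $\sigma^{t_j}\omega\in G$, and $c_n(\omega)=0$ otherwise. Define the part $J^n$ removed at time $n$ and the part $W^n$ that remains by $W^0_\omega=I$ and
\begin{equation}\label{eq:WJ}
J^n_\omega=c_n(\omega)R\,\bar\LL_{\sigma^{n-1}\omega}W^{n-1}_\omega,
\qquad W^n_\omega+J^n_\omega=\bar\LL_{\sigma^{n-1}\omega}W^{n-1}_\omega .
\end{equation}
The vectors $v_j=W^{t_j}_\omega v$ satisfy $v_{j+1}=Q_{\sigma^{t_j}\omega}v_j$. The event $\{t_j=n\}$ belongs to $\FF_n$, and on it $v_j$ is $\FF_n$-measurable. So \eqref{eq:contract} gives $\EE\|v_j\|^q\le\theta^j\|v\|^q$. For $t_j<n\le t_{j+1}$ we have $\|W^n_\omega v\|+\|J^n_\omega v\|\le C\|v_j\|$. Hence
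\begin{equation}\label{eq:sum}
\EE\sum_{n\ge0}\big(\|W^n_\omega v\|^q+\|J^{n+1}_\omega v\|^q\big)\le C\|v\|^q\qquad(v\in X).
\end{equation}
Let $X_0$ be the range of $R$. Applying \eqref{eq:sum} to a basis of $X_0$ and using invariance of $\PP$, we see that
\[
\Gamma(\omega)=\sum_{k\ge0}\Big(\big\|W^k_{\sigma^{-k}\omega}|_{X_0}\big\|+\big\|J^{k+1}_{\sigma^{-k}\omega}|_{X_0}\big\|\Big)
\]
has a finite $q$th moment. In particular $\log^+\Gamma$ is integrable.

Now let $\tilde X=\ell^1(\mathbb Z;X_0)$. A coordinate $y_k$ with $k\ge0$ represents a piece removed $k$ steps ago, and negative coordinates represent pieces still to arrive. Define $\Phi_\omega\colon\tilde X\to X$ and $\tilde\LL_\omega\colon\tilde X\to\tilde X$ by
\[
\Phi_\omega y=\sum_{k\ge0}W^k_{\sigma^{-k}\omega}y_k,\qquad
(\tilde\LL_\omega y)_j=
\begin{cases}
y_{j-1}&\text{if }j\ne0,\\
y_{-1}+\sum_{k\ge0}J^{k+1}_{\sigma^{-k}\omega}y_k&\text{if }j=0.
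\end{cases}
\]
Both are strongly measurable, with norm at most $1+\Gamma(\omega)$. By \eqref{eq:WJ},
\begin{equation}\label{eq:intertwine}
\Phi_{\sigma\omega}\tilde\LL_\omega y=\bar\LL_\omega\Phi_\omega y+y_{-1}.
\end{equation}
Each $\tilde\LL^{(n)}_\omega$ is the sum of an isometry and a finite-rank operator, so the index $\kappa^*$ of $\tilde\LL$ is at most $0$. Theorem \ref{thm:GTQ} gives $\tilde X=\tilde U(\omega)\oplus\tilde\VV_\eta(\omega)$, where $\tilde U$ is a bundle all of whose rates exceed $\eta$.

\begin{claim}\label{clm:existence}
$U(\omega)=\Phi_\omega\tilde U(\omega)$ is an $\alpha$-complete bundle.
\end{claim}

\begin{proof}
Let $p^-$ be restriction to the negative coordinates. Then $\|p^-\tilde\LL^{(n)}_\omega y\|\le\|y\|$, whereas unit vectors of $\tilde U(\omega)$ grow uniformly exponentially by Lemma \ref{lem:bundle}(a). So $\|p^-|_{\tilde U}\|$ tends to zero along orbits, and therefore vanishes. By \eqref{eq:intertwine}, $U$ is a bundle.

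Given $v\in X$, define $y=y(\omega,v)$ by $y_{-n}=J^n_\omega v$ for $n\ge1$ and $y_k=0$ for $k\ge0$. By \eqref{eq:sum}, almost surely $y\in\tilde X$ and $W^n_\omega v$ is bounded. The coordinate of $\tilde\LL^{(n-1)}_\omega y$ with index $-1$ is $J^n_\omega v$. So \eqref{eq:WJ} and \eqref{eq:intertwine} give, by induction,
\[
\bar\LL^{(n)}_\omega v=W^n_\omega v+\Phi_{\sigma^n\omega}\tilde\LL^{(n)}_\omega y .
\]
Write $y=y'+y''$ with $y'\in\tilde U(\omega)$ and $y''\in\tilde\VV_\eta(\omega)$, and let $u=\Phi_\omega y'$. As $y'$ has no negative coordinates,
\[
\bar\LL^{(n)}_\omega(v-u)=W^n_\omega v+\Phi_{\sigma^n\omega}\tilde\LL^{(n)}_\omega y''.
\]
Since $\log^+\Gamma(\sigma^n\omega)=o(n)$, we obtain $\lambda(\omega,v-u)\le\eta+\int b\,d\PP<\alpha$.
\end{proof}

\subsection{Uniqueness of the Oseledets splitting}

The bundle just constructed depends on several choices and may be larger than necessary. We now remove the excess.

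\begin{claim}\label{clm:unique}
For each $\alpha>\kappa_c$ there is a smallest $\alpha$-complete bundle $U_\alpha$. If $\beta\ge\alpha$, then $U_\beta=U_\alpha^{>\beta}$.
\end{claim}

\begin{proof}
If $U$ is $\alpha$-complete, so is $U^{>\alpha}$. If $U'$ is also $\alpha$-complete, then by \eqref{eq:trivial} the components of a vector $v$ in $U^{>\alpha}$ and in $U'^{>\alpha}$ agree almost surely. Thus $U\cap U'$ is $\alpha$-complete. It follows that an $\alpha$-complete bundle $U_\alpha$ of least dimension is contained in every other one, and that $U_\alpha=U_\alpha^{>\alpha}$.

For $\beta\ge\alpha$, the bundle $U_\alpha^{>\beta}$ is $\beta$-complete. It therefore contains $U_\beta$, and the component of each $v$ in it lies almost surely in $U_\beta$. So $U_\beta\oplus\bigoplus_{\alpha<\lambda\le\beta}U_\alpha^\lambda$ is $\alpha$-complete, and by minimality it is all of $U_\alpha$.
\end{proof}

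\begin{proof}[Proof of Theorem \ref{thm:MET}]
Take for the $E_i$ the non-zero bundles $U_\alpha^\lambda$. By Claim \ref{clm:unique} and Lemma \ref{lem:bundle}(b), these do not depend on $\alpha<\lambda$, and they are the only possible choice. The proof of Claim \ref{clm:existence} shows that $\pi_\omega v$ is the image of $y(\omega,v)$ under a bounded linear map depending only on $\omega$. Moreover $y(\omega,v)$ is linear in $v$, and $\EE\|y(\cdot,v)\|^q\le C\|v\|^q$ by \eqref{eq:sum}. This gives continuity in probability.
\end{proof}

\subsection{Smooth vectors and singular values}\label{sec:smooth}

\begin{proposition}\label{prop:smooth}
In Theorem \ref{thm:MET}, let $X$ be a Hilbert space. Let $H\subset X$ be a dense subspace with its own Hilbert norm, such that the inclusion is Hilbert--Schmidt and $\LL_\omega H=H$. Let $\alpha>\kappa_c$. Then the following hold almost surely.
\begin{enumerate}
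\item[(a)] $H\subset U_\alpha(\omega)\oplus\VV_\alpha(\omega)$, the map $\pi_\omega\colon H\to U_\alpha(\omega)$ is bounded and onto, and $\limsup_n\frac1n\log\|\LL^{(n)}_\omega(I-\pi_\omega)\|_{H\to X}\le\alpha$.
\item[(b)] If the $\lambda_i$, listed with multiplicity, have a $k$th term $\mu_k$, then $\frac1n\log\sv_k(\LL^{(n)}_\omega\colon H\to X)\to\mu_k$. Otherwise the upper limit is at most $\kappa_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g=\sum_jg_je_j$, where $(e_j)$ is an orthonormal basis of $H$ and the $g_j$ are standard Gaussians, independent of each other and of $\omega$. Then $\EE\|g\|_X^2<\infty$. Let $B$ be a bounded operator on $X$ and $x\in X$ a unit vector. The variable $\langle Bg,x\rangle$ is Gaussian, and the supremum over $x$ of its standard deviation is $\|B\|_{H\to X}$. Hence $\|B\|_{H\to X}^q\le C\,\EE\|Bg\|^q$. Integrating \eqref{eq:sum} over $v=g$ gives
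\[
\sum_{n\ge0}\big(\|W^n_\omega\|_{H\to X}+\|J^{n+1}_\omega\|_{H\to X}\big)<\infty\quad\text{almost surely}.
\]
So the proof of Claim \ref{clm:existence} applies to all $v\in H$ at once, and $\pi_\omega$ is bounded on $H$. The estimate in (a) follows from the uniform boundedness principle.

On $H$ we have $\pi_{\sigma\omega}\LL_\omega=\LL_\omega\pi_\omega$, so $\pi_\omega H$ is a bundle. By density and continuity in probability, it contains $\pi_\omega v$ almost surely for each $v\in X$. It is therefore $\alpha$-complete, and equals $U_\alpha$.

For (b), take $\alpha<\mu_k$. The vectors of $H$ with no component of rate above $\mu_k$ form a closed subspace of codimension less than $k$. Uniform boundedness on this subspace gives the upper bound. By surjectivity, some $k$-dimensional subspace of $H$ is mapped injectively by $\pi_\omega$ into $\bigoplus_{\lambda_i\ge\mu_k}E_i(\omega)$. Part (a) and Lemma \ref{lem:bundle}(a) then give the lower bound. If there is no $k$th term, then $\ker\pi_\omega$ has codimension less than $k$ for every $\alpha>\kappa_c$.
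\end{proof}

\section{Applications}\label{sec:apps}

From now on we consider a random incompressible flow, with $\FF_0$ generated by the $\omega_j$, $j<0$. All conditional expectations are computed from regular conditional probabilities.

Embed $M$ isometrically in a Euclidean space, and regard derivatives of maps of $M$ as matrices that vanish on normal vectors. There is an integrable function $K(\omega)\ge0$ such that $f_\omega$, $f_\omega^{-1}$ and $D(f_\omega^{-1})$ are $e^{K(\omega)}$-Lipschitz. For $0<s\le1$ the norm of $\LL_\omega$ on $H^{-s}$ is at most $e^{sK(\omega)}$, so $\LL$ is a cocycle there. We denote its conditional index by $\kappa_c(s)$. Since $r>d/2$, Proposition \ref{prop:smooth} applies with $H=H^r$.

For $z=(x,\xi)\in S^*M$ put
\[
a_n(\omega,z)=\big|(Df^{(n)}_\omega(x))^{-\top}\xi\big|,\qquad
N_n(\omega,x)=\big\|(Df^{(n)}_\omega(x))^{-1}\big\| .
\]
Then $a_{n+j}(\omega,z)=a_n(\omega,z)\,a_j(\sigma^n\omega,\hat f^{(n)}_\omega z)$ and $e^{-S_nK}\le a_n\le N_n\le e^{S_nK}$. Volume preservation gives $N_n\ge1$.

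\subsection{Application I: Flows that are coexpanding on average}

The symbol computation in the next proof is the one underlying \cite{BFPS,DD}. Here we keep a logarithm inside the expectation, which is what leads to a sharp bound.

\begin{proposition}\label{prop:index}
Let $0<s\le1$ and $t=2s$. Put
\[
h_T=\sup_\nu\EE\Big[\log\int a_T^{-t}\,d\nu\,\Big|\,\FF_0\Big],
\]
where $\nu$ ranges over the probability measures on $S^*M$. Then $\kappa_c(s)\le\frac1{2T}\int h_T\,d\PP$ for every $T\ge1$.
\end{proposition}

\begin{proof}
The supremum may be taken over a countable dense set of measures, so $h_T$ is measurable. It is integrable because $K$ is. Fix $\gamma>\frac1{2T}\int h_T\,d\PP$.

We first show that $\PP(h_n<2\gamma n)\to1$. For a given $\nu$ let $I_j=\log\int a_j^{-t}\,d\nu$. Then $I_{j+T}-I_j=\log\int a_T(\sigma^j\omega,\cdot)^{-t}\,d\nu_j$ for an $\FF_j$-measurable probability $\nu_j$. Hence $\EE[I_{j+T}-I_j|\FF_j]\le h_T\circ\sigma^j$. Summing over $0\le j<n$ and using $|I_{j+1}-I_j|\le tK\circ\sigma^j$, we get
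\[
h_n\le\EE\Big[\tfrac1TS_nh_T+tS_TK+t(S_TK)\circ\sigma^n\,\Big|\,\FF_0\Big].
\]
After division by $n$, the right side tends to $\frac1T\int h_T\,d\PP$ in $L^1$, as required.

Now fix $n$. Let $R_j$ be the orthogonal projection onto the first $j$ eigenfunctions of $\Delta$, and let
\[
\Psi_{j,\delta}=\sup_{\|v\|_{H^{-s}}\le1}\EE\Big[\log\big(\delta+\|(I-R_j)\LL^{(n)}_\omega v\|_{H^{-s}}\big)\,\Big|\,\FF_0\Big].
\]
This decreases as $j\uparrow\infty$ and as $\delta\downarrow0$. To prove that $\gamma$ is admissible, it is enough to show that the limit is at most $h_n/2$.

Fix $\delta$ and a past under which $S_nK$ is integrable. Choose $v_j$ attaining $\Psi_{j,\delta}$ to within $1/j$. Along a subsequence, $v_j$ converges weakly to some $v$. The functions $u_j=(1-\Delta)^{-s/2}(v_j-v)$ tend weakly to zero in $L^2$, and $\limsup\|u_j\|_{L^2}\le1$. A further subsequence has a microlocal defect measure \cite{Gerard}. This is a positive measure $\nu$ on $S^*M$, of mass at most one, such that for every classical pseudodifferential operator $B$ of order zero, $\langle Bu_j,u_j\rangle$ tends to the $\nu$-integral of the principal symbol of $B$. For every $\omega$, the operator
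\[
B=(1-\Delta)^{s/2}(\LL^{(n)}_\omega)^{-1}(1-\Delta)^{-s}\LL^{(n)}_\omega(1-\Delta)^{s/2}
\]
is of this kind, with principal symbol $a_n(\omega,\cdot)^{-t}$. As $\LL^{(n)}_\omega$ is unitary on $L^2$, we have $\langle Bu_j,u_j\rangle=\|\LL^{(n)}_\omega(v_j-v)\|_{H^{-s}}^2$. Also $(I-R_j)\LL^{(n)}_\omega v\to0$. So along the subsequence,
\[
\limsup_j\|(I-R_j)\LL^{(n)}_\omega v_j\|^2_{H^{-s}}\le\int a_n(\omega,\cdot)^{-t}\,d\nu\quad\text{for every }\omega .
\]
We may enlarge $\nu$ to a probability, and the integral is then at least $e^{-tS_nK}$. Fatou's lemma gives
\[
\lim_j\Psi_{j,\delta}\le\tfrac12h_n+\EE\big[\log(1+\delta e^{sS_nK})\,\big|\,\FF_0\big].
\]
The last term tends to zero with $\delta$.
\end{proof}

\begin{corollary}\label{cor:coexp}
Suppose that $\int\inf_z\EE[\log a_T(\cdot,z)|\FF_0]\,d\PP>0$ for some $T$. Then $\kappa_c(s)<0$ for all small $s>0$. Consequently $\LL^{(n)}_\omega\colon H^r\to H^{-s}$ is almost surely given by finitely many Oseledets spaces up to an exponentially small error, as in Proposition \ref{prop:smooth}(a).
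\end{corollary}

\begin{proof}
Since $|\log a_T|\le S_TK$, Hoeffding's lemma and the trivial bound give
\[
\log\int a_T^{-t}\,d\nu\le-t\int\log a_T\,d\nu+\min\{2tS_TK,\ \tfrac12t^2(S_TK)^2\}.
\]
The last term has expectation $o(t)$, by dominated convergence. So $\int h_T\,d\PP<0$ for small $t$.
\end{proof}

For independent maps, the hypothesis is the condition of coexpansion on average of \cite{DD}. The law of the maps may be finitely supported.

\subsection{Application II: Exact rates for non-degenerate flows}

We now assume that the flow is non-degenerate. By continuity in $z$, the bound in Definition \ref{def:flow} holds for all $z$ outside a single null set, so it applies to $\HH$-measurable points $z$.

Fix $0<s<1/2$, and put $t=2s$ and $\eta=(1-t)/2$. Let $Z_n(\omega)=\int N_n^{-t}\,dm$. We have $|\log Z_{n+1}-\log Z_n\circ\sigma|\le tK$, so $\liminf\frac1n\log Z_n$ is almost surely a finite constant $\Lambda\le0$.

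Every $d\times d$ matrix $A$ satisfies $|A\xi|\ge\|A\|\,|\langle\xi,e\rangle|$ for some unit vector $e$. Since $t+\eta<1$, there is $C_0\ge1$ such that
\begin{equation}\label{eq:sphere}
\int_{S^{d-1}}|A\xi|^{-u}\,d\xi\le C_0\|A\|^{-u}\qquad\text{for }u\in\{t,t+\eta\},
\end{equation}
where $d\xi$ is the uniform probability. This is the source of the restriction $s\le1/2$.

For an interval of integers $I=[i,i+j)$, write $N_I(x)=N_j(\sigma^i\omega,f^{(i)}_\omega x)$ and $Z_I=Z_j(\sigma^i\omega)$. Given a partition of $[0,n)$ into intervals, let $P_n(x)=\prod_IN_I(x)$, so that $P_n\ge N_n$. The next lemma shows that $P_n$ is close to $N_n$ on the trajectories that dominate $Z_n$. In other words, stretching along these trajectories is hardly ever undone.

\begin{lemma}\label{lem:blocks}
For each $\epsilon>0$ there is $T_1$ such that, almost surely, for all large $n$ there is a partition of $[0,n)$ into intervals of length at most $T_1$ with
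\[
\int(P_n/N_n)^\eta\,N_n^{-t}\,dm\le e^{n(\Lambda+4\epsilon)}.
\]
In particular $\frac1n\log Z_n\to\Lambda$ almost surely.
\end{lemma}

\begin{proof}
For $I=[i,i+j)$ and $z=(x,\xi)$ put
\[
u_I(z)=\frac{N_j(\sigma^i\omega,x)^\eta\,a_j(\sigma^i\omega,z)^{-t-\eta}}{C_0Z_I}.
\]
This depends only on the maps indexed by $I$, and $\int u_I\,d\hat m\le1$ by \eqref{eq:sphere}.

Let $T_0$ be large. Call a family $\mathcal I$ of intervals in $[\ell,n)$ \emph{spaced} if each has length at least $T_0$ and at least $\ell$ integers lie between any two of them. For such a family let
\[
\Xi_{\mathcal I}=\int\prod_{I\in\mathcal I}u_I\big(\hat f^{(\min I)}_\omega z\big)\,d\hat m(z).
\]
Condition on all the maps except the $\ell$ that immediately precede the last interval. This fixes every factor but the last, and by non-degeneracy the last has conditional expectation at most $D$. By induction, $\EE\,\Xi_{\mathcal I}\le D^{\#\mathcal I}$. Now $\#\mathcal I\le n/T_0$, and there are at most $\sum_{k\le n/T_0}\binom{n+1}{2k}$ spaced families. If $T_0$ is large enough, Markov's inequality and the Borel--Cantelli lemma show that almost surely, for all large $n$,
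\begin{equation}\label{eq:spaced}
C_0^{\#\mathcal I}\,\Xi_{\mathcal I}\le e^{\epsilon n}\quad\text{for every spaced }\mathcal I .
\end{equation}

We select $\mathcal I$ as in Steele's proof of Kingman's theorem \cite{Steele}. By the ergodic theorem applied to truncations of $K$, there is $\beta>0$ with the following property: almost surely, for large $n$, the sum of $K(\sigma^i\omega)$ over any set of at most $\beta n$ indices in $[0,n)$ is at most $\epsilon n$. We may assume that $\beta|\Lambda|\le\epsilon$ and $T_0\ge4\ell/\beta$. Let $\Omega_1$ be the set on which $\log Z_j\le j(\Lambda+\epsilon)$ for some $j\in[T_0,T_1]$, and choose $T_1$ so that $\PP(\Omega_1)>1-\beta/4$.

Start at $i=\ell$. If $\sigma^i\omega\in\Omega_1$, select $[i,i+j)$ with the least such $j$ and move to $i+j+\ell$. Otherwise move to $i+1$. Stop once $i>n-T_1$. For large $n$, this gives a spaced family $\mathcal I$ that leaves at most $\beta n$ indices uncovered. Complete it to a partition using singletons.

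We have $N_n\ge a_n$, and $a_n$ factors over the partition. As $t+2\eta=1$, a singleton $\{i\}$ contributes a factor of at most $e^{K(\sigma^i\omega)}$ to $P_n^\eta a_n^{-t-\eta}$. Therefore
\[
\int P_n^\eta N_n^{-t-\eta}\,dm\le e^{\epsilon n}\,C_0^{\#\mathcal I}\,\Xi_{\mathcal I}\prod_{I\in\mathcal I}Z_I .
\]
The last product is at most $e^{n(\Lambda+2\epsilon)}$, and \eqref{eq:spaced} completes the estimate. The final assertion holds because $P_n\ge N_n$.
\end{proof}

Thus $\Lambda=\Lambda(t)$ in the notation of \eqref{eq:Lambda}.

\begin{lemma}\label{lem:upper}
$\kappa_c(s)\le\frac12\Lambda(2s)$.
\end{lemma}

\begin{proof}
We have $a_{T+\ell}(\omega,z)^{-t}\le e^{tS_\ell K}a_T(\sigma^\ell\omega,\hat f^{(\ell)}_\omega z)^{-t}$. Jensen's inequality, non-degeneracy and \eqref{eq:sphere} give, for any probability $\nu$,
\[
\EE\Big[\log\int a_{T+\ell}^{-t}\,d\nu\,\Big|\,\HH\Big]\le t\,\EE[S_\ell K|\HH]+\log\big(DC_0Z_T\circ\sigma^\ell\big).
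\]
Since $\FF_0\subset\HH$, it follows that $\int h_{T+\ell}\,d\PP\le C+\int\log Z_T\,d\PP$. As $Z_T\le1$, Fatou's lemma gives $\limsup_T\frac1T\int\log Z_T\,d\PP\le\Lambda$. Now apply Proposition \ref{prop:index}.
\end{proof}

For the lower bound we find many balls on which the inverse flow is nearly affine.

\begin{lemma}\label{lem:good}
Let $\delta>0$ and $F=(f^{(n)}_\omega)^{-1}$. Almost surely, for all large $n$, there are a Borel set $Y\subset M$ and a number $P\ge1$, depending measurably on $(\omega_j)_{j\ge0}$, such that
\begin{equation}\label{eq:mass}
P^{-t}m(Y)\ge e^{n(\Lambda-\delta)}
\end{equation}
and such that, with $\rho=e^{-3\delta n}/P$, all $y\in Y$ and $y'\in B(y,2\rho)$ satisfy
\begin{equation}\label{eq:affine}
e^{-\delta n}P\le\|DF(y)\|\le2P,\qquad\|DF(y')-DF(y)\|\le e^{-2\delta n}P .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:blocks} with $\epsilon=\eta\delta/8$. The set where $P_n>e^{\delta n}N_n$ contributes at most $e^{n(\Lambda-\eta\delta/2)}=o(Z_n)$ to $Z_n$. On its complement, $P_n^{-t}\ge e^{-t\delta n}N_n^{-t}$. The values of $P_n$ lie in $[1,e^{S_nK}]$, which meets $O(n)$ dyadic ranges. Since $t<1$, there is a power of two $P$ for which
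\[
Y=f^{(n)}_\omega\{x:P\le P_n(x)<2P,\ P_n(x)\le e^{\delta n}N_n(x)\}
\]
satisfies \eqref{eq:mass}. We take the least such $P$. The first part of \eqref{eq:affine} holds because $\|DF(y)\|=N_n(Fy)$.

Write $F=F_k\circ\cdots\circ F_1$ with $k\le n$, where each $F_i$ inverts the maps in one interval of the partition. The intervals have bounded length and $\max_{j<n}K(\sigma^j\omega)=o(n)$. So all the $DF_i$ have a common Lipschitz constant $L_n=e^{o(n)}$. Put $\vartheta=12L_ne^{-3\delta n}$, which is less than $1/n$ for large $n$.

Let $y_i$ and $y_i'$ be the successive images of $y_0=y$ and $y'_0=y'$, and let $n_i=\|DF_i(y_{i-1})\|$. Then $n_i\ge1$ and $\prod_in_i=P_n(Fy)<2P$. On the ball of radius $12e^{-3\delta n}$ about $y_{i-1}$, the matrix $DF_i$ is within $\vartheta$ of $DF_i(y_{i-1})$. By induction,
\[
d(y_i,y'_i)\le2\rho(1+1/n)^in_1\cdots n_i\le12e^{-3\delta n}.
\]
The chain rule now gives
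\[
\|DF(y')-DF(y)\|\le\prod_i(n_i+\vartheta)-\prod_in_i\le2P\big((1+\vartheta)^n-1\big),
\]
which is at most $e^{-2\delta n}P$ for large $n$.
\end{proof}

For small $\rho$, let $\mathcal M_\rho u(y)$ be the average of $u$ against a smooth probability density supported in $B(y,\rho)$, of size $O(\rho^{-d})$ and with gradient $O(\rho^{-d-1})$. By Schur's test, $\mathcal M_\rho$ has norm $O(1)$ on $L^2$ and norm $O(1/\rho)$ from $H^{-1}$ to $L^2$. By interpolation,
\begin{equation}\label{eq:mollify}
\|u\|_{H^{-s}}^2\ge c\,\rho^{t}\,\|\mathcal M_\rho u\|_{L^2}^2 .
\end{equation}

\begin{proposition}\label{prop:lower}
\begin{enumerate}
\item[(a)] Almost surely, for every $k$,
\[
\liminf_n\tfrac1n\log\sv_k(\LL^{(n)}_\omega\colon H^r\to H^{-s})\ge\tfrac12\Lambda .
\]
\item[(b)] If $\varphi\in L^2$ is non-zero almost everywhere and $\epsilon>0$, then
\[
\PP\big(\|\LL^{(n)}_\omega\varphi\|_{H^{-s}}\ge e^{n(\Lambda/2-\epsilon)}\big)\to1 .
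\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Take $Y,P,\rho$ from Lemma \ref{lem:good}. In what follows, constants may depend on $k$ but not on $n$ or $\delta$. After replacing $Y$ by a subset with a fixed proportion of its measure, we may assume that one of the Euclidean coordinate functions $\chi$ satisfies $|\nabla(\chi\circ F)|\ge ce^{-\delta n}P$ on $Y$. Let $p$ be any polynomial of degree less than $k$ whose coefficient vector has norm one, and let $u=p\circ\chi\circ F=\LL^{(n)}_\omega(p\circ\chi)$.

From $y\in Y$, follow the geodesic in the direction of $\nabla(\chi\circ F)$ for a distance $\rho/2$. Its unit tangent changes by $O(\rho)$. By \eqref{eq:affine}, the derivative of $\chi\circ F$ along it changes by $O(e^{-2\delta n}P)$. So $\chi\circ F$ sweeps out an interval of length at least $ce^{-4\delta n}$, inside a fixed bounded range. By Lagrange interpolation, there is a point $y'$ on the geodesic with $|u(y')|\ge ce^{-4(k-1)\delta n}$.

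Put $\rho'=e^{-4k\delta n}/P$, so that $\rho'=o(\rho)$. Since $|\nabla u|\le CP$ on $B(y,2\rho)$, the oscillation of $u$ on $B(y',2\rho')$ is $O(e^{-4k\delta n})$. For large $n$ it follows that $|\mathcal M_{\rho'}u|\ge e^{-4k\delta n}$ on $B(y',\rho')\subset B(y,\rho)$.

A maximal $2\rho$-separated subset of $Y$ has at least $c\,m(Y)\rho^{-d}$ points, and the $\rho$-balls about them are disjoint. By \eqref{eq:mollify} and \eqref{eq:mass},
\[
\|u\|^2_{H^{-s}}\ge c\,(\rho')^t\,e^{-8k\delta n}(\rho'/\rho)^d\,m(Y)\ge c\,e^{n(\Lambda-C\delta)} .
\]
This holds for every $p$, and $\|p\circ\chi\|_{H^r}\le C$. The functions $p\circ\chi$ therefore span a $k$-dimensional space, and $\sv_k^2\ge ce^{n(\Lambda-C\delta)}$. Let $\delta\to0$.

(b) Apply Lemma \ref{lem:good} at $\sigma^\ell\omega$. Then $F,Y,P,\rho$ are $\HH$-measurable, and are defined on an event in $\HH$ whose probability tends to one. Put $g=(f^{(\ell)}_\omega)^{-1}$ and $u=\LL^{(n+\ell)}_\omega\varphi=\varphi\circ g\circ F$. For Borel sets $B,B'\subset M$, volume preservation gives
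\[
\int_{B'}\PP(gx\in B|\HH)\,dm(x)=\int_B\PP(f^{(\ell)}_\omega x\in B'|\HH)\,dm(x)\le D\,m(B)\,m(B').
\]
By continuity, the conditional law of $gx$ is at most $Dm$ for every $x$.

For $y\in Y$, the number $\mathcal M_\rho u(y)$ is the average of $\varphi\circ g$ against an $\HH$-measurable probability supported within distance $3e^{-3\delta n}$ of $Fy$. So for any continuous $\psi$,
\[
\EE\big[\,|\mathcal M_\rho u(y)-\varphi(gFy)|\,\big|\,\HH\big]\le2D\|\varphi-\psi\|_{L^1}+\EE[w_n|\HH],
\]
where $w_n$ is the modulus of continuity of $\psi\circ g$ at $3e^{-3\delta n}$. Taking an infimum over countably many $\psi$, we bound the left side by a variable $e_n$ that does not depend on $y$ and satisfies $\EE e_n\to0$.

For $c_1>0$, the conditional probability that $|\mathcal M_\rho u(y)|<c_1$ is then at most $D\,m(|\varphi|<2c_1)+e_n/c_1$. By Markov's inequality, with probability at least $1-2D\,m(|\varphi|<2c_1)-o(1)$ we have $|\mathcal M_\rho u|\ge c_1$ on at least half of $Y$. In that case \eqref{eq:mollify} and \eqref{eq:mass} give $\|u\|_{H^{-s}}^2\ge c\,c_1^2\,e^{n(\Lambda-4\delta)}$. Since $c_1$ and $\delta$ are arbitrary, (b) follows.
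\end{proof}

\begin{proof}[Proof of the Main Theorem]
Lemma \ref{lem:blocks} gives \eqref{eq:Lambda} for $0<t<1$. The functions $t\mapsto\frac1n\log Z_n$ are non-increasing and have Lipschitz constants $S_nK/n$, which are almost surely bounded. So the limit exists on $[0,1]$, and it is continuous and non-increasing there.

For $0<s<1/2$, Lemma \ref{lem:upper} allows us to apply Theorem \ref{thm:MET} and Proposition \ref{prop:smooth} in $H^{-s}$ at any level $\alpha>\frac12\Lambda(2s)$. We check that the result does not depend on $s$. Let $s<s'<1/2$, and let primes denote objects in $H^{-s'}$. By Lemma \ref{lem:bundle}(d), $U_\alpha$ has the same rates in both spaces, and clearly $\VV_\alpha\subset\VV'_\alpha$. So \eqref{eq:trivial} gives $\pi_\omega v=\pi'_\omega v$ almost surely, for each $v\in H^{-s}$. Both maps are bounded and onto on $H^r$, so $U_\alpha=U'_\alpha$, with the same decomposition.

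Let the $\lambda_i$ and $E_i$ be all those obtained in this way, for $s<1/2$ and $\alpha>\frac12\Lambda(2s)$. Let $\pi_{i,\omega}$ be the components of $\pi_\omega$. We have $\lambda_i\le0$ because $\LL$ preserves the $L^2$ norm. Let $\lambda_\varphi(\omega)$ be the largest $\lambda_i$ for which $\varphi$ has a non-zero component in $E_i(\omega)$, or $-\infty$ if there is none.

For $s<1/2$, part (1) is Proposition \ref{prop:smooth}(a). Part (2) combines Propositions \ref{prop:smooth}(b) and \ref{prop:lower}(a). Part (3) combines Theorem \ref{thm:MET} and Proposition \ref{prop:lower}(b).

It remains to treat $H^{-1/2}$. Any $\alpha>\frac12\Lambda(1)$ exceeds $\frac12\Lambda(2s)$ for some $s<1/2$, so (1) follows using Lemma \ref{lem:bundle}(d). If $\|u\|_{L^2}\le1$, then
\[
\|u\|_{H^{-s}}^{1/(2s)}\le\|u\|_{H^{-1/2}}\le\|u\|_{H^{-s}} .
\]
By the max-min formula, the same inequalities hold between the singular values. Letting $s\uparrow1/2$ gives (2) and (3).
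\end{proof}

The $\lambda_i$ play the role of Ruelle--Pollicott resonances for a single realization of the flow.

\begin{corollary}\label{cor:corr}
Let $\varphi\in H^r$ and $\psi\in H^{1/2}$ be real or complex-valued. Almost surely,
\[
\limsup_{n\to\infty}\frac1n\log\Big|\int\varphi\cdot\psi\circ f^{(n)}_\omega\,dm\Big|
\]
is either at most $\frac12\Lambda(1)$ or equal to one of the $\lambda_i$.
\end{corollary}

\begin{proof}
Complexify the $E_i$ if necessary. By part (1) of the Main Theorem, it is enough to show that for $u\in E_i(\omega)$ the sequence $\langle\LL^{(n)}_\omega u,\psi\rangle$, $n\ge0$, either vanishes identically or has upper exponential rate $\lambda_i$.

The vectors for which it vanishes form a subspace $O(\omega)$, which $\LL_\omega$ maps injectively into $O(\sigma\omega)$. Its dimension is thus constant, and $O$ is a bundle. For some $j$ and $c>0$, there is a set of $\omega$ of positive measure on which
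\[
\max_{0\le n\le j}|\langle\LL^{(n)}_\omega u,\psi\rangle|\ge c\operatorname{dist}(u,O(\omega))\quad\text{for all }u\in E_i(\omega).
\]
If $u\notin O(\omega)$, Lemma \ref{lem:bundle}(a) gives $\operatorname{dist}(\LL^{(n)}_\omega u,O(\sigma^n\omega))\ge e^{n\lambda_i-o(n)}$. Apply the displayed inequality at the times when the orbit visits that set.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{example}[Small noise]
Choose finitely many divergence-free vector fields whose lifts span every tangent space of $S^*M$. This is possible because, in a volume-preserving chart, the germ of any trace-free affine field has a compactly supported divergence-free extension. Let $g$ be the composition of their flows for independent times, uniform on $[-\epsilon,\epsilon]$. For small $\epsilon$, the map from the times to $\hat gz$ is a submersion, uniformly in $z$. So $\hat gz$ has a uniformly bounded density.

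Now let $(f_j)$ be any random incompressible flow, for instance a constant or quasi-periodic one. Let $(g_j)$ be independent copies of $g$, independent of $(f_j)$. Then $(g_j\circ f_j)$ is ergodic, and it is non-degenerate with $\ell=1$.
\end{example}

\begin{example}[Kraichnan flows]
Consider a Stratonovich equation driven by finitely many smooth divergence-free fields whose lifts to $S^*M$ satisfy the parabolic H\"ormander condition. The time-one maps have $C^2$ norms with finite moments \cite{Kunita}, and the lifted diffusion has a smooth transition density. So the flow is non-degenerate.
\end{example}

The last two examples are on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. We write $A^+(p)$ and $A^-(p)$ for the upper and lower unipotent $2\times2$ matrices with off-diagonal entry $p$.

\begin{lemma}\label{lem:homog}
Let the maps be independent. Suppose that the law $\nu$ of $(f(x)-x,Df(x))$ on $\mathbb T^2\times SL(2,\mathbb R)$ does not depend on $x$. Suppose also that some convolution power of $\nu$ is the image of Haar measure on a torus under a real-analytic map that has rank $5$ at some point. Then the flow is non-degenerate.
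\end{lemma}

\begin{proof}
By analyticity, the set where the fifth singular value of the derivative is less than $\epsilon$ has measure $O(\epsilon^c)$ for some $c>0$. The rest of the torus is covered by $O(\epsilon^{-C})$ balls of radius comparable to $\epsilon$, on each of which the inverse function theorem applies along parallel $5$-planes. So the convolution power gives a set of Haar measure $V$ mass $O(\epsilon^c+\epsilon^{-C'}V)$. Optimizing in $\epsilon$ shows that it has a density in $L^p$ for some $p>1$. By Young's inequality, a higher power $\nu^{*\ell}$ has a bounded, compactly supported density. This is the law of $(f^{(\ell)}_\omega(x)-x,Df^{(\ell)}_\omega(x))$, and $\hat f^{(\ell)}_\omega z$ is the image of that pair under a submersion depending smoothly on $z$.
\end{proof}

\begin{example}[Pierrehumbert's flow]
Each step applies $(x,y)\mapsto(x+a\sin(y+\phi),y)$ and then $(x,y)\mapsto(x,y+a\sin(x+\phi'))$, with $a\ne0$ and independent uniform phases. The two shears contribute $(a\sin\theta\,e_1,A^+(a\cos\theta))$ and $(a\sin\theta'\,e_2,A^-(a\cos\theta'))$, with $\theta,\theta'$ independent and uniform.

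Take three steps, with angles $(\frac\pi2,\frac\pi2,0,0,\frac\pi2,\frac\pi2)$. The matrix product is $A_0=A^-(a)A^+(a)$. Varying the third and fourth angles gives the two translations. Varying the first, second and fifth gives, after left translation, the directions $e_{12}$, $e_{21}$ and $A_0^{-1}e_{12}A_0$, where the $e_{ij}$ are matrix units. The last of these has a diagonal entry $a(1+a^2)\neq0$. So the rank is $5$, and the Main Theorem applies.

The flow is exponentially mixing \cite{BCG}, so $\mu_2<0$. Since $\Lambda(2s)\to0$ as $s\to0$, its almost sure mixing exponent in $H^{-s}$ is exactly $\frac12\Lambda(2s)$ for all small $s$. This is local control.
\end{example}

\begin{example}[Global control]
We use Blaschke factors, following \cite{SBJ,GTQ2}. Write $\mathbb T^2=\{(z,w):|z|=|w|=1\}$. Fix $0<a<1$ and let $b(z)=(z+a)/(1+az)$. Each step applies
\[
(z,w)\mapsto(\zeta_1z\,b(\zeta_2w),w)\quad\text{and then}\quad(z,w)\mapsto(z,\zeta_3w\,b(\zeta_4z)),
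\]
where the $\zeta_i$ are independent and uniform on the circle. In angle coordinates the displacement is uniform and the derivative is $A^-(p')A^+(p)$. Here $p$, $p'$ and the displacement are independent, and $p,p'$ have the law of $(1-a^2)/|1+a\zeta_1|^2$. The map $(p,p',p'')\mapsto A^+(p'')A^-(p')A^+(p)$ has rank $3$ when $p'\ne0$. So Lemma \ref{lem:homog} applies with two steps.

We first bound $\Lambda(1)$. We have $\PP(p\ge1)=\pi^{-1}\arccos a$. Let $j=\lceil\pi/\arccos a\rceil$, and consider a block of $2j$ steps. With probability more than $1/3$, it has some $p'\ge1$ in its first half and some $p\ge1$ in its second. The upper left entry of its matrix is then at least $2$. That entry is always at least $1$, and it is supermultiplicative. So the expectation of $\int N_{2jn}^{-1}\,dm$ is at most $(5/6)^n$, and
\[
\Lambda(1)\le-\frac{\log(6/5)}{2j}\le-c\sqrt{1-a}.
\]

On the other hand, the maps extend holomorphically to the bidisk and fix its centre. The first coordinate of $f^{(n)}_\omega$ is therefore $z\,h_n(z,w)$, with $h_n$ holomorphic and $|h_n(0,0)|=a^n$. For every $\omega$ and every $k\ge1$,
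\[
\Big|\int\bar z^{\,k}\cdot z^k\circ f^{(n)}_\omega\,dm\Big|=a^{kn}.
\]
By Corollary \ref{cor:corr}, $k\log a$ is one of the $\lambda_i$ whenever it exceeds $\frac12\Lambda(1)$. As $a\to1$, the number of such $k$ grows at least like $(1-a)^{-1/2}$. For $a$ close to $1$ we thus have $\mu_2\ge\log a>\frac12\Lambda(1)$, and the mix-norm is governed by a coherent structure.
\end{example}

\end{document}
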